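\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\len}{len}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\title{Injectivity radii, normal closures, and Dehn surgery on knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that once the injectivity radius of a closed hyperbolic manifold exceeds a universal constant, every element of its fundamental group has free normal closure, and attaching a disk along any primitive closed geodesic gives an aspherical space. Consequently, the hyperbolic manifolds obtained by Dehn surgery on knots in $S^3$ have uniformly bounded injectivity radius, even though they can Benjamini--Schramm converge to $\HH^3$. The same theorem yields perfect hyperbolic groups with property~(T) that are not normally generated by one element.
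\end{abstract}

\maketitle

\section{Introduction}

The injectivity radius $\inj(M)$ of a closed hyperbolic manifold is half the length of its shortest closed geodesic. From dimension three on it is a topological invariant, and one would like to know what a large value says about the topology. Brock and Dunfield \cite{BD} showed that a $3$-manifold whose injectivity radius is large at most points can have any first homology group. Here we show that if the injectivity radius is large at every point, then the normal subgroups of $\pi_1(M)$ are severely restricted.

We write $\nc{w}$ for the normal closure of an element $w$. The \emph{weight} of a group is the least number of elements that normally generate it. Our main result is:

\begin{theorem}\label{thm:main}
There is a constant $R_0$ with the following property. Let $M$ be a closed hyperbolic manifold, of any dimension, with $\inj(M)>R_0$, and let $w$ be a nontrivial element of $\pi_1(M)$. Then $\nc{w}$ is a free group. If $w$ is not a proper power, then the space $M\cup_w D^2$ is aspherical.
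\end{theorem}

\noindent
No condition is placed on the geodesic representing $w$, which may be arbitrarily long and may fellow travel itself along its whole length. The theorem holds for any group acting on a Gromov hyperbolic space with large minimal displacement (Theorem~\ref{thm:full}). We describe three consequences before discussing the proof.

\subsection{Cooper's question}

Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE} answered a question of Cooper by finding rational homology $3$-spheres of arbitrarily large injectivity radius. Brock and Dunfield \cite{BD} ask whether integer homology spheres can do the same. A closed hyperbolic manifold does not have free fundamental group, so Theorem~\ref{thm:main} gives a negative answer for those of weight one.

\begin{corollary}\label{cor:weight}
If the fundamental group of a closed hyperbolic manifold $M$ has weight one, then $\inj(M)\le R_0$.
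\end{corollary}

This class is large. Until the work of Chen and Lodha \cite{ChL} in 2025, no homology sphere was known to lie outside it.

\subsection{Knots and Benjamini--Schramm convergence}

The basic source of homology spheres is $1/n$ surgery on a knot in $S^3$. Such manifolds can contain arbitrarily large embedded balls, by Purcell and Souto \cite{PS}. Kent and Purcell \cite{KP}, answering a question from \cite{BD}, showed that they can even Benjamini--Schramm converge to $\HH^3$. This means that for each $r$, the points of injectivity radius less than $r$ occupy a vanishing proportion of the volume. We show that the remaining thin part can never be removed.

\begin{corollary}\label{cor:knots}
Let $M'$ be a closed orientable $3$-manifold with no aspherical prime summand, for instance $S^3$, a lens space, or a connected sum of copies of $S^1\times S^2$. Every hyperbolic manifold $M$ obtained by Dehn surgery on a knot in $M'$ has $\inj(M)\le R_0$.
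\end{corollary}

Adams and Reid \cite{AR} bounded the length of the shortest geodesic in a hyperbolic knot complement in such an $M'$. Hodgson and Kerckhoff \cite{HK} showed that all but $60$ fillings of a one-cusped hyperbolic manifold have a short core geodesic. Those results do not control the hyperbolic metrics of the remaining fillings.

\subsection{The Wiegold problem}

Wiegold asked in the 1970s whether every finitely generated perfect group has weight one. Chen and Lodha \cite{ChL} gave the first counterexamples, by proving that a free product of nontrivial left-orderable groups has weight at least two. Our theorem gives a different mechanism, which needs neither a splitting nor an order on the group.

\begin{corollary}\label{cor:T}
There is a nontrivial torsion-free hyperbolic group which is perfect, has property~(T), and in which every element has free normal closure. In particular, its weight is at least two.
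\end{corollary}

A group with property~(T) has no quotient that is a nontrivial free product, so these examples cannot be derived from the theorem of \cite{ChL}.

\subsection{One-relator quotients}

For free groups, Theorem~\ref{thm:full} is the theorem of Cohen and Lyndon \cite{CoL}. Hempel \cite{Hem} developed one-relator theory for surface groups. In a general hyperbolic group, the normal closure of a suitable \emph{high power} of an element of infinite order is free, by Gromov \cite{Gro} and Delzant \cite{Del}. We show that large injectivity radius makes the power unnecessary.

Two other properties of free groups are known to persist under this hypothesis. Subgroups with few generators are free \cite{Gro,KW,Arz}, and so are ideals with few generators in the group algebra \cite{AD}. The normal closure of an element is usually infinitely generated, so those results do not apply to it directly.

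\subsection{Proof sketch}

Small cancellation theory would prove the theorem if the axis of $w$ had only short overlaps with its translates. We remove the long overlaps by absorbing them into a subgroup $H$ containing $w$. While $H$ has bounded rank, it is free and is modeled on a metric graph. Absorbing an overlap shortens this graph, and when the rank goes up, the graph shortens by the full length of the overlap. This keeps the rank bounded.

We then apply small cancellation theory to the whole normal closure of $w$ in $H$. For this, its nontrivial elements must be much longer than the overlaps that remain. The difficulty is that a consequence of $w$ can be far shorter than $w$. For instance, $tat^{-1}a^{-n}$ has the consequence $[tat^{-1},a]$ for every $n$.

The main lemma is a quantitative Freiheitssatz that explains all such short consequences. Either they cross every edge used by $w$ many times, or $w$ is carried by a short graph of small rank. We choose $H$ at a scale where both alternatives give what we need. The proof of the lemma adapts the stacking argument of Louder and Wilton \cite{LW1,LW2}.

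\subsection{Open questions}

We do not decide the question of Brock and Dunfield for homology spheres of higher weight, and we have not computed $R_0$.

It is natural to ask whether any $k$ elements have free normal closure once $\inj(M)$ is large in terms of $k$. Our proof does not give this, because the Freiheitssatz fails for two relators. A positive answer would show that the number of components in a surgery description of $M$ grows with $\inj(M)$. Homology spheres of arbitrarily large surgery number were found only recently, using gauge theory \cite{DLM}.

\subsection{Outline of the rest of the paper}

Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:knots}, assuming Lemma~\ref{lem:key}. That lemma concerns only free groups and is proved in Section~\ref{sec:lemma}. Section~\ref{sec:ex} constructs the groups of Corollary~\ref{cor:T}.

\section{Proof of the main theorem}\label{sec:main}

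We prove the following more general statement.

\begin{theorem}\label{thm:full}
There is a constant $R$ with the following property. Let $G$ act by isometries on a $\delta$-hyperbolic geodesic space $X$, where $\delta>0$. Suppose that $d(x,gx)\ge R\delta$ for all $x\in X$ and all $g\neq1$. Then $\nc{w}$ is free for every $w\in G$. If $w$ is nontrivial and not a proper power, then $\nc{w}$ has a free basis $\{gwg^{-1}\}$, where $g$ ranges over a set of representatives for $G/\nc{w}$.
\end{theorem}

\subsection{Small cancellation}

We use the geometric small cancellation theorem, which goes back to Delzant and Gromov \cite{DG} and Coulon \cite{Cou}, in the following form.

\begin{theorem}\label{thm:sc}
There is an integer $\Lambda\geq 1$ with the following property. Let $G$ act by isometries on a $\delta$-hyperbolic geodesic space $X$, where $\delta>0$. Let $H\le G$ preserve a nonempty $\delta$-quasiconvex set $Q$, and let $N\neq 1$ be a normal subgroup of $H$. Suppose that for some $\Delta\ge\delta$:
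\begin{enumerate}
\item for every $g\notin H$, the $100\delta$-neighborhoods of $Q$ and $gQ$ meet in a set of diameter at most $\Delta$;
\item $d(x,vx)\ge\Lambda\Delta$ for all $x\in X$ and all nontrivial $v\in N$.
\end{enumerate}
Then the normal closure $L$ of $N$ in $G$ is the free product of the groups $gNg^{-1}$, where $g$ ranges over a set of representatives for $G/LH$.
\end{theorem}

This is \cite[Proposition~6.23 and Theorem~5.35]{DGO}, applied to a strongly quasiconvex neighborhood of $Q$. After rescaling and coning off, the conjugates of $N$ form a very rotating family whose apices are indexed by $G/H$. There is one free factor for each $L$-orbit of apices; see also \cite{BDDKPS}. Note that $L\cap H=N$, because a nontrivial free factor is its own normalizer.

\subsection{Carrier graphs}

From now on $G$ and $X$ are as in Theorem~\ref{thm:full}, rescaled so that $\delta=1$. We use the standard facts about quasigeodesics and quasiconvex sets in hyperbolic spaces without further comment. In the next two lemmas, $O(1)$ denotes a quantity bounded in terms of $r$ alone.

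A \emph{carrier graph} is a finite connected metric graph $Y$, together with a homomorphism $\pi_1(Y)\to G$ and an equivariant $1$-Lipschitz map from the universal cover of $Y$ to $X$. Its \emph{group} is the image of $\pi_1(Y)$, its \emph{rank} is $b_1(Y)$, and $\len(Y)$ is its total length. A loop shorter than $R$ maps to the identity of $G$. Hence $\len(Y)\ge R$ whenever the group of $Y$ is nontrivial.

We can prune vertices of valence one, suppress those of valence two, straighten the edges to geodesics, and collapse edges of length zero. None of this changes the group or increases the rank or the length. Afterwards, a graph of rank at most $r$ has at most $3r$ edges, and we call it \emph{reduced}.

The freeness in the next lemma is known \cite{Gro,KW,Arz}. We also need the multiplicative constant to be independent of $r$, so we give a proof. It uses short carrier graphs, as in White \cite{Whi}.

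\begin{lemma}\label{lem:tree}
For each $r$ there is $C\ge1$ such that the following holds when $R$ is large enough in terms of $r$. Every nontrivial subgroup $A\le G$ generated by at most $r$ elements acts freely, minimally and cocompactly on a simplicial metric tree $T_A$, and there is an equivariant map $\phi_A\colon T_A\to X$ with
\begin{equation}\label{eq:qi}
\tfrac12\, d(p,q)-C\le d(\phi_Ap,\phi_Aq)\le d(p,q).
\end{equation}
In particular $A$ is free. Moreover, $Q_A=\phi_A(T_A)$ is $C$-quasiconvex.
\end{lemma}

\begin{proof}
Consider the carrier graphs with group $A$ and rank at most $r$. Among those whose length is within $1$ of the infimum, choose a reduced one $Y$ of least rank. Let $T$ be its universal cover and $\phi\colon T\to X$ its map. Every embedded cycle in $Y$ has length at least $R$. Otherwise the cycle would map to the identity, and deleting one of its edges would lower the rank without changing the group.

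Let $p,q\in T$ with $d(p,q)<R$, so that $[p,q]$ embeds in $Y$. Let $I\subset[p,q]$ be a segment contained in one edge. Add to $Y$ a new edge from $p$ to $q$, mapped to a geodesic from $\phi p$ to $\phi q$, and delete the interior of $I$. This preserves the group and the rank, so
\begin{equation}\label{eq:swap}
\len(I)\le d(\phi p,\phi q)+1.
\end{equation}

We claim that $d(\phi p,\phi q)\ge d(p,q)-O(1)$. The segment $[p,q]$ consists of at most $3r+1$ pieces of edges, and we induct on their number. Let $[x,q]$ be the last piece. By induction $\phi([p,x])$ is a uniform quasigeodesic, so it is within Hausdorff distance $O(1)$ of a geodesic $[\phi p,\phi x]$. Let $\tau$ be the Gromov product of $\phi p$ and $\phi q$ at $\phi x$, and let $y\in[x,q]$ be at distance $\tau$ from $x$. Then $\phi y$ is within $O(1)$ of $[\phi p,\phi x]$, hence within $O(1)$ of $\phi p'$ for some $p'\in[p,x]$. Applying \eqref{eq:swap} to $[x,y]\subset[p',y]$ gives $\tau=O(1)$. The claim follows, since
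\[
d(\phi p,\phi q)=d(\phi p,\phi x)+d(x,q)-2\tau .
\]

Now suppose $d(p,q)\ge R$. Divide $[p,q]$ into segments with lengths $\ell_i$ between $R/5$ and $2R/5$. By the claim, the images of consecutive division points are at distance at least $\ell_i-O(1)$, and the Gromov product at each interior division point is $O(1)$. For large $R$, the local-to-global estimate for broken geodesics gives
\[
d(\phi p,\phi q)\ge\sum_i\big(\ell_i-O(1)\big)\ge \tfrac12\,d(p,q).
\]
This proves \eqref{eq:qi}, which forces $\pi_1(Y)\to A$ to be injective. Take $T_A=T$ and $\phi_A=\phi$. Quasiconvexity follows from the stability of quasigeodesics, after enlarging $C$.
\end{proof}

\subsection{Main construction}

Fix $r$, and let $C$ be the constant of Lemma~\ref{lem:tree} for $r+1$ generators. Choose $T_A$ and $\phi_A$ for each nontrivial subgroup $A$ with at most $r+1$ generators. We say that $A$ has \emph{overlaps at most $\Delta$} if, for every $g\notin A$, the $100C$-neighborhoods of $Q_A$ and $gQ_A$ meet in a set of diameter at most $\Delta$.

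\begin{lemma}\label{lem:close}
Suppose $R$ and $\Delta$ are large enough in terms of $r$. Let $Y_0$ be a carrier graph with nontrivial group $A_0$ such that
\[
\rank(Y_0)+6\len(Y_0)/\Delta<r+1 .
\]
Then $A_0$ is contained in a subgroup of rank at most $r$ with overlaps at most $\Delta$.
\end{lemma}

\begin{proof}
We may assume $Y_0$ is reduced. If $A_i$ has rank at most $r$ and some $t_i\notin A_i$ violates the overlap condition, set $A_{i+1}=\langle A_i,t_i\rangle$. Suppose $A_0,\dots,A_k$ have been constructed. It suffices to show that $\rank(A_k)\le r$ and that $k$ is bounded in terms of $\len(Y_0)$.

The group $A_k$ has at most $r+1$ generators. We work in the single tree $T=T_{A_k}$, with its map $\phi$, so that errors do not accumulate from step to step. Let $T_i\subset T$ be the minimal subtree of $A_i$, and put $V_i=\len(T_i/A_i)$.

\emph{The initial length.} Send each vertex of the universal cover of $Y_0$, equivariantly, to a point of $T$ whose image under $\phi$ is almost nearest to the image of that vertex. Projection to a quasiconvex set increases distances by at most $O(1)$. By \eqref{eq:qi}, the endpoints of an edge of length $\ell$ therefore go to points at distance at most $2\ell+O(1)$. The segments joining these pairs form an $A_0$-invariant subtree, which contains $T_0$. Since $\len(Y_0)\ge R$, we get
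\begin{equation}\label{eq:V0}
V_0\le2\len(Y_0)+O(1)\le3\len(Y_0).
\end{equation}

\emph{The overlaps in the tree.} Fix $i<k$ and write $t=t_i$. Each point of $T_{A_i}$ lies on the axis of some $a\in A_i$. The axes of $a$ in $T_{A_i}$ and in $T$ map to uniform $a$-invariant quasigeodesics, which are within $O(1)$ of each other. Thus $Q_{A_i}$ lies within $O(1)$ of $\phi(T_i)$.

By the choice of $t$ and \eqref{eq:qi}, there are points $p,q\in T_i$ and $p',q'\in tT_i$ such that $d(p,p')$ and $d(q,q')$ are $O(1)$, while $d(p,q)\ge\Delta-O(1)$. Hence $T_i\cap tT_i$ contains a segment $J$ of length $\Delta/2$. In particular $A_{i+1}T_i$ is connected, so it equals $T_{i+1}$, and the map
\[
\pi\colon T_i/A_i\longrightarrow T_{i+1}/A_{i+1}
\]
is onto. It is locally isometric on edges, so
\begin{equation}\label{eq:drop}
V_i-V_{i+1}=\int_{T_{i+1}/A_{i+1}}\big(\#\pi^{-1}(y)-1\big)\,dy .
\end{equation}

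\emph{Every step shortens the graph.} Let $x\in J$. The points $x$ and $t^{-1}x$ have distinct images in $T_i/A_i$, because $t\notin A_i$ and the action on $T$ is free. These images lie in the same fiber of $\pi$. Cycles in $T_i/A_i$ have length at least $R$, so the image of $J$ has length at least $\min(\Delta/2,R)$. By \eqref{eq:drop},
\[
V_i-V_{i+1}\ge\tfrac12\min(\Delta/2,R)\geq 1.
\]
Together with \eqref{eq:V0}, this bounds $k$.

\emph{Steps that raise the rank.} Suppose $\rank(A_{i+1})=\rank(A_i)+1$. Free groups of finite rank are Hopfian, so $A_{i+1}=A_i*\langle t\rangle$. We now use the length count for independent systems of isometries, as in \cite{GLP}. Make each fiber $\pi^{-1}(y)$ into a graph, with one edge joining the images of $t^{-1}x$ and $x$ for each $x\in J$ lying over $y$.

This graph is a forest. Indeed, following an embedded cycle gives a word, alternating between $t^{\pm1}$ and elements of $A_i$, that fixes a point of $T$. A cancellation in this word would mean that the cycle traverses some edge and at once returns along it. So the word is nontrivial in $A_i*\langle t\rangle$, contradicting freeness of the action.

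Hence at most $\#\pi^{-1}(y)-1$ points of $J$ lie over $y$, and \eqref{eq:drop} gives $V_i-V_{i+1}\ge\Delta/2$. By \eqref{eq:V0}, the rank rises at most $6\len(Y_0)/\Delta$ times, each time by one. Therefore $\rank(A_k)\le r$.
\end{proof}

The remaining ingredient is the following, which we prove in Section~\ref{sec:lemma}. Maps of graphs send edges to edges, and a graph mapping to $Y$ is given the edge lengths pulled back from $Y$.

\begin{lemma}\label{lem:key}
Let $Y$ be a finite connected metric graph, and let $u\colon S\to Y$ be an immersed loop that is not a proper power. Let $v$ be a shortest homotopically nontrivial loop in the normal closure of $u$ in $\pi_1(Y)$. Then $u$ factors through a surjection $S\to Z$ onto a graph $Z$ such that, for some integer $j\ge1$,
\[
\rank(Z)\le j+1\qquad\text{and}\qquad\len(v)\ge j\len(Z).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
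Put $K=26\Lambda$ and $r=2K$. These are universal constants, and hence so is $C$. Let $w\ne1$. Say that a carrier graph \emph{carries $w$} if its group contains a conjugate of $w$. Let $m(s)$ be the infimum of the lengths of the carrier graphs of rank at most $s$ that carry $w$. Then $R\le m(s)<\infty$ for all $s\geq 1$. Define
\[
\mu=\min\big(m(K)/K,\ m(2K)\big)\qquad\text{and}\qquad\Delta=13\mu .
\]
Since $\Delta\ge13R/K$, we can choose a universal $R$ so large that Lemmas~\ref{lem:tree} and~\ref{lem:close} apply and $\Delta\ge C$.

We choose a carrier graph $Y_0$ whose group contains $w$, as follows. If $\mu=m(K)/K$, take $Y_0$ of rank at most $K$ and length at most $2K\mu$, so that $6\len(Y_0)/\Delta<K$. Otherwise, take $Y_0$ of rank at most $2K$ and length at most $2\mu$, so that $6\len(Y_0)/\Delta<1$. In both cases Lemma~\ref{lem:close} gives a free subgroup $H\ni w$ of rank at most $2K$ with overlaps at most $\Delta$.

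Let $Y=T_H/H$. Write $w$ as a power of an element $u$ that is not a proper power in $H$, and apply Lemma~\ref{lem:key} to the immersed loop representing $u$. Both $Z$ and its image in $Y$ are carrier graphs that carry $w$. If $j<K$, then $Z$ has rank at most $K$, so
\[
\len(v)\ge\len(Z)\ge m(K)\ge K\mu .
\]
If $j\ge K$, we use that the image of $Z$ is a subgraph of $Y$ and so has rank at most $2K$. This gives
\[
\len(v)\ge K\len(Z)\ge K\,m(2K)\ge K\mu .
\]

Let $N$ be the normal closure of $w$ in $H$. It lies in that of $u$, so each of its nontrivial elements has translation length at least $K\mu=2\Lambda\Delta$ on $T_H$. By \eqref{eq:qi}, such an element has stable translation length at least $\Lambda\Delta$ on $X$, and so moves every point at least that far.

Now apply Theorem~\ref{thm:sc} with $Q=Q_H$ and with $C$ in place of $\delta$. The group $L=\nc{w}$ is a free product of conjugates $gNg^{-1}$ of the free group $N$, so it is free.

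If $w$ is not a proper power, the Cohen--Lyndon theorem \cite{CoL} says that $N$ has a free basis $\{hwh^{-1}\}$, where $h$ ranges over a set of representatives for $H/N$. Since $g$ ranges over representatives for $G/LH$ and $L\cap H=N$, the products $gh$ form a set of representatives for $G/L$. This gives the required basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The spaces $\HH^n$ are $\delta$-hyperbolic with $\delta$ independent of $n$, so Theorem~\ref{thm:full} applies with $R_0=R\delta/2$. It remains to prove asphericity when $w$ is not a proper power.

Let $M_L$ be the cover of $M$ corresponding to $L=\nc{w}$. The universal cover of $M\cup_wD^2$ is obtained from $M_L$ by attaching one disk for each element of $\pi_1(M)/L$. The manifold $M_L$ is aspherical, and by Theorem~\ref{thm:full} the attaching loops are freely homotopic to the members of a free basis of $\pi_1(M_L)$. So the universal cover is homotopy equivalent to a wedge of circles with a disk attached to each, and is contractible.
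\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
Suppose $\inj(M)>R_0$. The manifolds $M$ and $M'$ are Dehn fillings of a common knot exterior $E$. The core of the solid torus in $M$ represents a power, possibly trivial, of some nontrivial $u\in\pi_1(M)$ that is not a proper power. The space $B=M\cup_uD^2$ is aspherical by Theorem~\ref{thm:main}, and $[M]\neq0$ in $H_3(B;\Q)$.

The inclusion $M\to B$ is null-homotopic on the solid torus, so up to homotopy it factors through the collapsing map $M\to E/\partial E$. Composing instead with the collapsing map $M'\to E/\partial E$, we get a map $M'\to B$ that sends $[M']$ to $\pm[M]$. As $B$ is aspherical, this map factors through the classifying space of $\pi_1(M')$. Thus $H_3(\pi_1(M');\Q)\ne0$. But $\pi_1(M')$ is a free product of finite and infinite cyclic groups, so this homology group vanishes, a contradiction.
\end{proof}

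\section{Proof of the main lemma}\label{sec:lemma}

\subsection{Stackings}

Louder and Wilton \cite{LW1} proved that an immersed loop $u\colon S\to Y$ that is not a proper power lifts to an embedding $S\to Y\times\mathbb R$, called a \emph{stacking}. A stacking totally orders the preimages of each vertex and of each edge of $Y$. If $s<s'$ are edges of $S$ over the same edge of $Y$, then each endpoint of $s$ is below the corresponding endpoint of $s'$. Reversing all the orders gives another stacking.

The count below is the one behind the one-relator pushout inequality of \cite{LW2}. That inequality requires the boundary of a complex to cover the relator only sparsely, which a disk diagram need not do. We obtain Lemma~\ref{lem:key} by keeping track of the error contributed by the boundary.

\subsection{The pushout of a diagram}

We orient the edges of $Y$, and pull these orientations back to all other graphs. By a \emph{cell} of a graph we mean a vertex or an edge.

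Let $D$ be a van Kampen diagram for $v$ over $u$ with the least number $n$ of faces. The loop $v$ is immersed, and $\partial D$ is an embedded circle. For otherwise $\partial D$ would split at a vertex into two shorter loops, each homotopically nontrivial in $Y$ and each bounding a subdiagram. So $D$ is a disk, and its $1$-skeleton $\Gamma$ has $\chi(\Gamma)=1-n$.

The faces have attaching maps $\alpha_1,\dots,\alpha_n\colon S\to\Gamma$ lifting $u$. Minimality rules out cancelling pairs of faces. That is,
\begin{equation}\label{eq:red}
\alpha_1(s),\dots,\alpha_n(s)\text{ are distinct for each edge $s$ of $S$.}
\end{equation}

Let $Z$ be the quotient of $S\sqcup\Gamma$ obtained by identifying each cell $s$ of $S$ with all the cells $\alpha_i(s)$. Then $Z$ is a graph mapping to $Y$, and $u$ factors through a surjective immersion $S\to Z$. Let $j$ be the least number of times that $\partial D$ crosses an edge of $Z$. Then $\len(v)\ge j\len(Z)$.

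\begin{proof}[Proof of Lemma~\ref{lem:key}]
It is enough to show that $\chi(Z)\ge-j$, which says that $\rank(Z)\le j+1$. This also forces $j\ge1$. Indeed, if $j=0$ then $Z$ has rank at most one and is covered by an immersed loop, so it is a circle. The homotopically nontrivial loop $\partial D$ then crosses all of its edges, a contradiction.

For each cell $z$ of $Z$, define a bipartite graph $W_z$. Its vertices are the cells of $S$ and of $\Gamma$ that lie over $z$. For each such cell $s$ of $S$ and each $i$, it has an edge from $s$ to $\alpha_i(s)$. By the definition of $Z$, the graph $W_z$ is connected. Counting cells gives
\[
\sum_z(-1)^{\dim z}\chi(W_z)=\chi(S)+\chi(\Gamma)-n\chi(S)=1-n,
\]
and hence
\begin{equation}\label{eq:chi}
\chi(Z)=1-n+\sum_z(-1)^{\dim z}\,b_1(W_z).
\end{equation}

Fix a stacking. For a cell $s$ of $S$ over $z$, let $W_{<s}$ be the subgraph of $W_z$ spanned by all its vertices from $\Gamma$ together with those from $S$ that are below $s$. Let $c(s)$ be the number of components of $W_{<s}$ that contain some $\alpha_i(s)$. Adding $s$ and its $n$ edges to $W_{<s}$ raises the first Betti number by $n-c(s)$. So $b_1(W_z)$ is the sum of $n-c(s)$ over the cells $s$ above $z$. Since $S$ has equally many vertices and edges, \eqref{eq:chi} becomes
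\begin{equation}\label{eq:chi2}
\chi(Z)=1-n+\sum_{\text{edges }s}c(s)-\sum_{\text{vertices }x}c(x).
\end{equation}

Suppose $x$ is an endpoint of the edge $s$. Passing to corresponding endpoints maps $W_{<s}$ into $W_{<x}$ and takes $\alpha_i(s)$ to $\alpha_i(x)$. Therefore $c(x)\le c(s)$. If $s$ and $s'$ are the two edges at $x$, it follows that
\[
\tfrac12\big(c(s)+c(s')\big)-c(x)\ \ge\ \tfrac12\big|c(s)-c(s')\big| .
\]
Summing around the circle $S$ and using \eqref{eq:chi2}, we obtain
\[
\chi(Z)\ge1-n+\max_sc(s)-\min_sc(s),
\]
where $s$ ranges over the edges of $S$. If $s$ is the lowest edge over some edge of $Z$, then $W_{<s}$ has no edges, and $c(s)=n$ by \eqref{eq:red}. Thus, for every stacking,
\begin{equation}\label{eq:min}
\chi(Z)\ge1-\min_sc(s).
\end{equation}

It remains to find a stacking and an edge $s$ with $c(s)\le j+1$. Let $z$ be an edge of $Z$ that $\partial D$ crosses exactly $j$ times. In $W_z$, the $j$ vertices coming from boundary edges of $D$ have valence one. Those coming from interior edges of $D$ have valence two, and their two neighbors are distinct by \eqref{eq:red}. Delete the former and suppress the latter. What remains is a connected graph $W$ without loops, whose vertices are the edges of $S$ over $z$.

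If $W$ has a single vertex $s$, then $c(s)=n=j$. Otherwise, let $P$ be a leaf in the block decomposition of $W$. Then $P$ has at least two vertices, contains at most one cut vertex of $W$, and stays connected when any one vertex is removed. Either its highest or its lowest vertex is not a cut vertex of $W$. Call that vertex $s$, and reverse the stacking if necessary so that $s$ is the highest.

All neighbors of $s$ in $W$ lie in $P$. Removing $s$ from $P$ leaves a connected graph whose vertices are below $s$. So all the $\alpha_i(s)$ that are interior edges of $D$ lie in one component of $W_{<s}$. At most $j$ of the $\alpha_i(s)$ are boundary edges, so $c(s)\le j+1$. Now \eqref{eq:min} gives $\chi(Z)\ge-j$.
\end{proof}

\section{Perfect examples}\label{sec:ex}

Call a finite presentation \emph{triangular} if each relator has length three and involves three different generators. Its \emph{incidence graph} is the bipartite graph joining each relator to its three generators. The \emph{degree} of a generator is its valence in this graph.

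\begin{lemma}\label{lem:geom}
For each $\ell$ there is $k$ with the following property. If the incidence graph of a triangular presentation has girth greater than $2k$, then the presentation complex has a locally $\mathrm{CAT}(-1)$ metric in which every loop of length at most $\ell$ is null-homotopic.
\end{lemma}

\begin{proof}
Take $k>6$, and make each face an equilateral hyperbolic triangle with angles $2\pi/k$. A cycle with $i$ edges in the link of the vertex gives a non-backtracking closed walk of length $2i$ in the incidence graph. Hence $i>k$, and the metric is locally $\mathrm{CAT}(-1)$ by the link condition \cite[II.5]{BH}.

Let $2\rho$ be the side length, which tends to infinity with $k$. The open ball of radius $\rho$ about the vertex is a cone on the link, so it is contractible. A loop of length at most $\ell$ that is not contained in this ball avoids the open ball of radius $\rho-\ell$.

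As $k\to\infty$, the part of a face outside the smaller ball converges to a compact subset of an ideal triangle. So a path in this part joining two different sides has length at least some $\eta>0$ that depends only on $\ell$. The complement of the vertex deformation retracts to the incidence graph, and our loop retracts to a closed walk of length at most $2\ell/\eta$. For large $k$ this walk is null-homotopic.
\end{proof}

\begin{lemma}\label{lem:perfect}
For every $k$ there is a triangular presentation of a perfect group with property~(T) whose incidence graph has girth greater than $2k$.
\end{lemma}

\begin{proof}
We may assume $k\geq 2$. We start from the permutation model of \.Zuk \cite{Zuk}. Take generators $x_1,\dots,x_s$ and relators $x_i\,x_{\sigma_a(i)}\,x_{\tau_a(i)}$ for $1\le i\le s$ and $1\le a\le25$, where the $\sigma_a$ and $\tau_a$ are independent uniformly random permutations.

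The link of the vertex is a $75$-regular bipartite graph. Its biadjacency matrix is a sum of three matrices, each a sum of $25$ independent uniform permutation matrices. With probability tending to one as $s\to\infty$, each of the three has norm at most $2\sqrt{24}+o(1)<25/2$ on vectors of sum zero \cite{BC}. The link is then connected and its normalized Laplacian has spectral gap greater than $1/2$, so the group has property~(T) \cite{Zuk}.

The incidence graph is a random $s$-fold cover of a fixed finite graph. Its numbers of short cycles are asymptotically independent Poisson variables \cite{GJR}, so its girth exceeds $2k$ with probability bounded away from zero. Fix a presentation with both properties. We take $s>4\beta+3$, where $\beta$ bounds the number of vertices in a ball of radius $2k$ in any graph of valence at most $77$.

We now kill the abelianization while preserving the following conditions. The girth exceeds $2k$, every generator has degree at most $77$, and the group is generated by a set of $s$ \emph{active} generators, each of degree at most $75$. Initially all generators are active. Call two generators \emph{distant} if they are more than $2k$ apart in the incidence graph.

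Suppose there is a nontrivial homomorphism $\psi$ to $\Z/p$, with $p$ prime. Choose an active generator $a$ with $\psi(a)\neq0$, and three more active generators that are distant from $a$ and from each other. Among these three we can find $b$ and $c$, and we can choose a sign, so that $\psi(a^{\pm1}bc)\neq0$. For $p=2$ take $\psi(b)=\psi(c)$, and for odd $p$ one of the two signs works. Add the relator $a^{\pm1}bc$. The girth still exceeds $2k$, but up to three active generators may now have degree $76$.

If $x$ is active of degree $76$, choose an active generator $y$ of degree at most $75$ that is distant from $x$. Add a new generator $z$ and the relator $z^{-1}xy$, and make $z$ active in place of $x$. The group is unchanged and is still generated by the active generators. The girth still exceeds $2k$, and $x$ retires with degree $77$. The number of active generators of degree $76$ does not increase, and the sum of the active degrees falls by $74$. So finitely many such moves restore all the conditions.

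Each round replaces the abelianization by a proper quotient. Since $\Z^s$ is Noetherian, the process ends with a perfect group. This group is a quotient of the initial one, so it has property~(T).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:T}]
All $\mathrm{CAT}(-1)$ spaces are $\delta$-hyperbolic for one universal $\delta$. Apply Lemmas~\ref{lem:geom} and~\ref{lem:perfect} with $\ell=R\delta$. We obtain a perfect group $G$ with property~(T) that is the fundamental group of a compact locally $\mathrm{CAT}(-1)$ complex. It is therefore torsion-free and hyperbolic. It is nontrivial because each edge is a geodesic loop.

The action of $G$ on the universal cover satisfies the hypothesis of Theorem~\ref{thm:full}, so every element has free normal closure. A nontrivial perfect group is not free, so no element normally generates $G$.
\end{proof}

\end{document}
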